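\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\Hf}{\mathcal H}
\newcommand{\1}{\mathbf 1}
\newcommand{\e}{\mathbf e}
\newcommand{\D}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Ext}{Ext}

\title{Closedness of cracks for a model of quasistatic brittle fracture}
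\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cracks produced by the Francfort--Marigo model of quasistatic brittle fracture. For the scalar model in dimension three, and for linearized elasticity in the plane, we prove that every weak evolution starting from a closed crack has at all times a crack which is closed in the interior of the body, up to a negligible set. Hence strong solutions exist in both settings. Without topological restrictions on the cracks, this was known only for antiplane shear in the plane.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and description of the model}
In this paper we prove that the cracks arising in a variational model of brittle fracture are closed sets. In the model, due to Francfort and Marigo \cite{FM}, a body is slowly deformed by a boundary displacement. A crack may grow but never heals, and it grows only if the elastic energy it releases pays for its area.

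Let $\Omega\subset\Omega'\subset\R^n$ be bounded open sets. The body occupies $\Omega$, and the displacement is prescribed on $\Omega'\setminus\overline\Omega$. We consider two settings, each with a space $X(U)$ of displacements on an open set $U$, a strain $\D v$, and a scalar product of strains.
\begin{enumerate}
\item[(S)] \emph{The scalar model, $n=3$.} Here $X(U)$ consists of the bounded $v\in SBV(U)$ with $\nabla v\in L^2$ and $\Hf^2(J_v)<\infty$, see \cite{AFP}. We set $\D v=\nabla v$ and $\langle\xi,\xi'\rangle_U=\int_U\xi\cdot\xi'$.
\item[(E)] \emph{Linearized elasticity, $n=2$.} Here $X(U)=GSBD^2(U)$, see \cite{DM}, $\D v=e(v)$ is the symmetrized gradient, and $\langle\xi,\xi'\rangle_U=\int_U\mathbb C\xi:\xi'$. The tensor $\mathbb C$ is constant, symmetric, and positive definite on symmetric matrices.
\end{enumerate}
We write $\|\cdot\|_U$ for the associated norm and omit $U$ when it is clear. The jump set of $v$ is $J_v$, and inclusions between cracks are meant up to $\Hf^{n-1}$-null sets. The load is a map $g\in W^{1,1}(0,T;H^1(\Omega'))$ with $g(t)\in X(\Omega')$ for all $t$.

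\begin{definition}\label{d:evol}
A \emph{quasistatic evolution} is a family $(u(t),\Gamma(t))$, $t\in[0,T]$, where $\Gamma(t)\subset\Omega'$ is a rectifiable set of finite $\Hf^{n-1}$ measure, $u(t)\in X(\Omega')$, $u(t)=g(t)$ on $\Omega'\setminus\overline\Omega$, $J_{u(t)}\subset\Gamma(t)$, and the following hold.
\begin{enumerate}[(i)]
\item \emph{Irreversibility:} $\Gamma(s)\subset\Gamma(t)$ for $s\le t$.
\item \emph{Stability:} for every $t$ and every $v\in X(\Omega')$ with $v=g(t)$ on $\Omega'\setminus\overline\Omega$,
\begin{equation}\label{e:stab}
\|\D u(t)\|_\Omega^2\le\|\D v\|_\Omega^2+\Hf^{n-1}(J_v\setminus\Gamma(t)).
\end{equation}
\item \emph{Energy balance:} for $s\le t$,
\begin{equation}\label{e:bal}
\|\D u(t)\|_\Omega^2+\Hf^{n-1}(\Gamma(t)\setminus\Gamma(s))=\|\D u(s)\|_\Omega^2+2\int_s^t\langle\D u(\tau),\D\dot g(\tau)\rangle_\Omega\,d\tau.
\end{equation}
\end{enumerate}
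\end{definition}

Such evolutions were constructed by Francfort and Larsen \cite{FL} for the scalar model in any dimension, and by Friedrich and Solombrino \cite{FS} for planar elasticity; see also \cite{DFT} for finite elasticity. They are weak solutions: nothing in the definition prevents $\Gamma(t)$ from being dense. The original model asks for \emph{strong} solutions, in which the crack is closed and the displacement solves the equilibrium equations in its complement.

For a single minimization this gap is well understood. De Giorgi, Carriero and Leaci \cite{DCL} proved that minimizers have an essentially closed jump set, and their theorem was extended to elasticity in \cite{CFI,CCI} and to quasiminimizers in \cite{FLS}. Much finer results are now available in the plane, see for instance \cite{De,LLN}. None of them applies to \eqref{e:stab}, which gives no reward for removing a crack. Indeed every $\Gamma$ is stable when $u=0$, so that closedness has to come from the history of the evolution.

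For evolutions, Dal Maso and Toader \cite{DT} and Chambolle \cite{Ch} obtained closed cracks in the plane by bounding a priori the number of their connected components. Without such a restriction, the only result we know is that of Babadjian and Giacomini \cite{BG}, who constructed strong solutions for the scalar model in the plane. They prove a density estimate for the time-discrete cracks by a two-dimensional argument: a short crack misses most circles. In space a crack of small area may cross every sphere, for instance as a thin tube, and one has to exclude that such a tube advances through many small increments.

\subsection{Main results}
Given a quasistatic evolution, we denote by $K(t)$ the support in $\Omega$ of the measure $\Hf^{n-1}\llcorner\Gamma(t)$. This set is relatively closed, increases with $t$, and contains $\Gamma(t)\cap\Omega$. Our main result is the following.

\begin{theorem}\label{thm:main}
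In either setting \textup{(S)} or \textup{(E)}, let $(u(t),\Gamma(t))$ be a quasistatic evolution with $\Hf^{n-1}(K(0)\setminus\Gamma(0))=0$. Then
\[
\Hf^{n-1}(K(t)\setminus\Gamma(t))=0\qquad\text{for every }t\in[0,T].
\]
In particular $\Gamma(t)\cap\Omega$ can be replaced by $K(t)$ in Definition \ref{d:evol}, and $u(t)$ is a smooth solution of the equilibrium equations in $\Omega\setminus K(t)$.
\end{theorem}

The evolutions of \cite{FL,FS} start from the jump set of a minimizer, which satisfies the assumption by the static theory \cite{DCL,CCI,FLS}. They are therefore strong solutions. We deduce Theorem \ref{thm:main} from a bound on the balls in which the crack has low density.

\begin{theorem}\label{thm:pack}
There exists $j_1>0$, depending at most on $\mathbb C$, with the following property. For every quasistatic evolution in setting \textup{(S)} or \textup{(E)} there is a constant $C_*$ such that, if $0<j\le j_1$, $t\in[0,T]$, and $B_{r_k}(x_k)\subset\Omega\setminus K(0)$ are disjoint balls with
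\[
x_k\in K(t),\qquad\Hf^{n-1}(\Gamma(t)\cap B_{r_k}(x_k))<j\,r_k^{n-1},
\]
then
\[
\sum_kr_k^{n-1}\le C_*\exp\bigl(-j^{-1/100}\bigr).
\]
\end{theorem}

Some comments are in order. First, the theorems apply to every evolution, however it was constructed, and no bound on the number of components of the initial crack is needed. They also cover the scalar model in the plane, since the product of such an evolution with an interval is an evolution of type (S), as one checks by slicing.

Second, for a single small ball Theorem \ref{thm:pack} gives
\[
\Hf^{n-1}(\Gamma(t)\cap B_r(x))\ge c\,r^{n-1}|\log r|^{-100}.
\]
We do not know whether the logarithm can be removed. For the solutions of \cite{BG} there is no such loss, and the Dirichlet boundary is treated as well, whereas our results are interior ones.

Finally, the scalar model for $n\ge4$ and linearized elasticity for $n\ge3$ are not covered by our proof.

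\subsection{Strategy of the proof and structure of the paper}
Our use of one-sided comparisons resembles the method by which De Philippis, Hirsch and Vescovo \cite{DHV} obtain density estimates for charged droplets. Their bulk energy is monotone under inclusion, and its drop controls the distance between the corresponding fields. Enlarging the set therefore bounds this distance by an area \cite[Lemmas 2.4 and 6.5]{DHV}. Where the set is small the field is then close to a harmonic one, and an iteration gives the lower density bound. In fracture, enlarging the crack is the only comparison available at a fixed time. We use it at all scales near a sphere, and we show that the resulting errors can be summed along a whole increasing chain of cracks.

In Section \ref{s:time} we sample the evolution at $N$ times. The area created in a region is at most the cost of undoing each of the $N$ increments there, plus an error $N^{-1/2}$. If the final crack has area $j\ll1$ in a unit ball, one increment can be undone at a cost $j^{5/4}$; this is proved in Section \ref{s:harm}. Adding these costs would give $Nj^{5/4}$, which is useless. The main estimate, Proposition \ref{p:local}, replaces the factor $N$ by a power of $\log(N/j)$.

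The reason for this gain, and for the restriction on the dimension, can be seen on an example. A crack of area $j$ in $\R^3$ can form $j/s$ tubes of width $s$ crossing a sphere, and all of them can be cut with an area $js$. The body outside the sphere acts on the inside through about $j/s$ parameters, and cutting turns out to be necessary only when a determinant of that size doubles. Up to logarithms this happens $j/s$ times, for a total cost $j^2$, whatever $s$ is. In $\R^n$ the same count gives $j^2s^{3-n}$. The determinant inequality is proved in Section \ref{s:det}, and the main estimate in Section \ref{s:3d} for setting (S) and in Section \ref{s:2d} for setting (E).

In Section \ref{s:proof} we iterate the main estimate. Since the error $N^{-1/2}$ is global, the iteration is run on many balls at once.

\section{Reduction to finitely many times}\label{s:time}

In this section we extract from Definition \ref{d:evol} the information that we need, and we state the main estimate.

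\begin{convention}
A constant is \emph{universal} if it depends at most on $\mathbb C$. The letter $C$ denotes universal constants, and $a\lesssim b$ means $a\le Cb$. We denote by $X_c(U)$ the elements of $X(U)$ with compact support in $U$, extended by zero.
\end{convention}

We say that a pair $(u,\Gamma)$ is \emph{stable in $U$} if $u\in X(U)$, $J_u\subset\Gamma$, and
\begin{equation}\label{e:S}
|\langle\D u,\D\phi\rangle|\le\|\D\phi\|\,\Hf^{n-1}(J_\phi\setminus\Gamma)^{1/2}\qquad\text{for all }\phi\in X_c(U).
\end{equation}
Testing \eqref{e:stab} with $u(t)+\lambda\phi$ and optimizing in $\lambda\in\R$, we see that $(u(t),\Gamma(t))$ is stable in $\Omega$. Stability is preserved by the rescaling $u\mapsto r^{-1/2}u(x+r\,\cdot)$. The choice $\phi=u\1_{B_\rho(x)}$, with $\rho\uparrow r$, gives
\begin{equation}\label{e:morrey}
\|\D u\|^2_{B_r(x)}\lesssim r^{n-1}\qquad\text{whenever }B_r(x)\subset U.
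\end{equation}

Given cracks $\Gamma_0\subset\dots\subset\Gamma_N$, displacements $u_i$ and an open set $O$, we set
\[
\cost_i(\phi;O):=\|\D\phi\|^2+\Hf^{n-1}(J_\phi\setminus\Gamma_i)+\Hf^{n-1}\bigl((J_{u_i-\phi}\cap O)\setminus\Gamma_{i-1}\bigr).
\]
This is the price of using $\phi$ to undo the $i$-th increment in $O$. The next lemma is a quantitative form of the fact that energetic solutions solve approximate incremental problems, compare \cite{MR}.

\begin{lemma}\label{l:time}
For every quasistatic evolution there is $C_*>0$ with the following property. Given $t\in[0,T]$ and $N\ge1$, there are times $0=t_0\le\dots\le t_N=t$ such that, with $u_i=u(t_i)$ and $\Gamma_i=\Gamma(t_i)$,
\[
\Hf^{n-1}\bigl((\Gamma(t)\setminus\Gamma(0))\cap O\bigr)\le3\sum_{i=1}^N\cost_i(\phi_i;O)+C_*N^{-1/2}
\]
for every open set $O\subset\Omega$ and all $\phi_1,\dots,\phi_N\in X_c(\Omega)$.
\end{lemma}

\begin{proof}
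In this proof $C'$ denotes constants that depend on the evolution, but not on $t$ or $N$. Choose the times so that $\int_{t_{i-1}}^{t_i}\|\D\dot g\|\le C'/N$, and let $a_i=\Hf^{n-1}(\Gamma_i\setminus\Gamma_{i-1})$. By \eqref{e:stab}, $\|\D u(\tau)\|\le\|\D g(\tau)\|\le C'$ for all $\tau$.

For $\tau\in[t_{i-1},t_i]$ the function $\psi=u(\tau)-u_i+g(t_i)-g(\tau)$ vanishes outside $\overline\Omega$ and jumps only on $\Gamma_i$. Hence $\langle\D u_i,\D\psi\rangle=0$ by \eqref{e:stab}. Together with \eqref{e:bal} this gives
\begin{equation}\label{e:pyth}
\|\D u(\tau)-\D u_i\|^2=\|\D u(\tau)\|^2-\|\D u_i\|^2-2\langle\D u_i,\D g(\tau)-\D g(t_i)\rangle\le a_i+\frac{C'}N.
\end{equation}

Let $\gamma=g(t_i)-g(t_{i-1})$. The function $v=u_i-\phi_i-\gamma$ is admissible at time $t_{i-1}$. By \eqref{e:S},
\[
\|\D v\|^2\le\|\D u_i\|^2-2\langle\D u_i,\D\gamma\rangle+3\|\D\phi_i\|^2+\Hf^{n-1}(J_{\phi_i}\setminus\Gamma_i)+2\|\D\gamma\|^2.
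\]
Splitting $J_v$ into its parts inside and outside $O$, we also have
\begin{multline*}
\Hf^{n-1}(J_v\setminus\Gamma_{i-1})\le a_i-\Hf^{n-1}\bigl((\Gamma_i\setminus\Gamma_{i-1})\cap O\bigr)\\
+\Hf^{n-1}(J_{\phi_i}\setminus\Gamma_i)+\Hf^{n-1}\bigl((J_{u_i-\phi_i}\cap O)\setminus\Gamma_{i-1}\bigr).
\end{multline*}
We insert these bounds in \eqref{e:stab} at time $t_{i-1}$, and use \eqref{e:bal} and then \eqref{e:pyth}:
\begin{align*}
\Hf^{n-1}\bigl((\Gamma_i\setminus\Gamma_{i-1})\cap O\bigr)&\le3\cost_i(\phi_i;O)+2\|\D\gamma\|^2+2\int_{t_{i-1}}^{t_i}\langle\D u(\tau)-\D u_i,\D\dot g\rangle\,d\tau\\
&\le3\cost_i(\phi_i;O)+\frac{C'}N\Bigl(a_i+\frac1N\Bigr)^{1/2}.
\end{align*}
Since $\sum_ia_i\le C'$, summing over $i$ and using the Cauchy--Schwarz inequality proves the lemma.
\end{proof}

\begin{proposition}[Main estimate]\label{p:local}
There is a universal $j_0>0$ such that the following holds in settings \textup{(S)} and \textup{(E)}. Let $N\ge2$ and $0<j\le j_0$. Let $\emptyset=\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_N\subset B_{10}$ satisfy $\Hf^{n-1}(\Gamma_N)\le j$, and let $(u_i,\Gamma_i)$ be stable in $B_{10}$ for $1\le i\le N$. Then there exist $\phi_i\in X_c(B_{10})$ such that
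\[
\sum_{i=1}^N\cost_i(\phi_i;B_1)\lesssim j^{5/4}L^{11},\qquad L:=\log(N/j).
\]
\end{proposition}

In its proof we shall choose radii by means of the following observation.

\begin{remark}\label{r:groups}
Suppose that each $i\in\{1,\dots,N\}$ comes with a set of good radii in $(2,3)$ of measure at least $1/2$. By averaging, for any set of indices some radius is good for at least half of them. Hence the indices can be split into at most $1+\log_2N$ groups, each having a common good radius.
\end{remark}

\section{Extension across small cracks and harmonic approximation}\label{s:harm}

In this section we work in setting (S) and show that a stable function with a small jump set is close to a harmonic one. We begin by removing the jumps. Results of this kind go back to \cite{DCL}, see also \cite{CFI,CCI,CCS}. We include a proof because we need a linear operator, and an exceptional set which depends only on the crack.

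\begin{lemma}\label{l:ext}
There is a universal $\theta_0>0$ with the following property. Let $U$ be either $\R^3$ or a ball of radius at least $1$ with $0\in\overline U$, let $B'=B_{19/20}$, and assume that $\Hf^2(\Gamma\cap B_1)\le\theta\le\theta_0$. Then there are a union $\omega$ of open balls whose radii satisfy $\sum_kr_k^2\lesssim\theta$, and a linear map
\[
T:\{z\in X(B_1\cap U):J_z\subset\Gamma\}\to H^1(B'\cap U),
\]
such that $Tz=z$ a.e.\ outside $\omega$, $\|\nabla Tz\|\lesssim\|\nabla z\|$, and $\|Tz\|_\infty\le\|z\|_\infty$. In particular $|\omega|\lesssim\theta^{3/2}$.
\end{lemma}

\begin{proof}
Let $\eps>0$ be a small universal constant, and call a ball $B$ of radius $r$ \emph{bad} if $\Hf^2(\Gamma\cap B_1\cap B)>\eps r^2$. By Vitali's lemma there are disjoint bad balls $B^k$ such that every bad ball meets some $B^k$ of at least half its radius. Let $\omega=\bigcup_k1000B^k$ and $\delta=\dist(\cdot,\R^3\setminus\omega)$. The bound on the radii is clear. Moreover $\delta\le10^{-3}$ if $\theta_0$ is small, and $B_r(x)$ is not bad when $r\ge\delta(x)/100$.

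Given $z$, let $G$ be the maximal function of $|\nabla z|\1_{B_1\cap U}$, and let $m(x,r)$ be a median of $z$ in $B_r(x)\cap U$. We claim that, if $x,x'\in U$, $B_{r'}(x')\subset B_r(x)\subset B_1$, $r'\ge r/100$ and $r\ge\delta(x)/100$, then
\begin{equation}\label{e:med}
|m(x,r)-m(x',r')|\lesssim r^{-2}\int_{B_r(x)\cap U}|\nabla z|\lesssim r\,G(x).
\end{equation}
Indeed, for $\tau$ between the two medians, both $\{z>\tau\}$ and its complement fill a fixed fraction of $B_r(x)\cap U$. This set is convex and contains a ball of radius $r/2$. By the relative isoperimetric inequality, $\{z>\tau\}$ has perimeter at least $2\eps r^2$ in it, provided $\eps$ is small. At most $\eps r^2$ of this perimeter lies on $J_z$, and \eqref{e:med} follows from the coarea formula.

Let $\{\varphi_k\}$ be a Whitney partition of unity on $\omega\cap B'\cap U$, subordinate to balls $B_{\delta(y_k)/10}(y_k)$ with centers in this set and bounded overlap. Define
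\[
\tilde z=\sum_km\bigl(y_k,\delta(y_k)/10\bigr)\varphi_k\quad\text{in }\omega,\qquad\tilde z=z\quad\text{outside }\omega.
\]
For $x\in\omega\cap B'\cap U$, \eqref{e:med} gives $|\tilde z(x)-m(x,\delta(x))|\lesssim\delta(x)G(x)$, and also $|\nabla\tilde z|\lesssim G(x)$ on $B_{\delta(x)/10}(x)\cap B'\cap U$. For a.e.\ $x\notin\omega$ we have $m(x,r)\to z(x)$ as $r\to0$. Summing \eqref{e:med} over dyadic radii, we obtain for a.e.\ $x\in B'\cap U$
\[
|\tilde z(x)-m(x,r)|\lesssim r\,G(x)\qquad\text{for }\delta(x)/10\le r\le1/20.
\]
It follows that
\[
|\tilde z(x)-\tilde z(y)|\lesssim|x-y|\,(G(x)+G(y))
\]
for $x,y\in B'\cap U$ outside a null set with $|x-y|\le1/40$. Indeed, if $10|x-y|<\max\{\delta(x),\delta(y)\}$ we use the gradient bound. Otherwise we compare both $m(x,|x-y|)$ and $m(y,|x-y|)$ with $m(x,2|x-y|)$. By difference quotients and the maximal theorem, $\tilde z\in H^1(B'\cap U)$ and $\|\nabla\tilde z\|\lesssim\|\nabla z\|$.

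Finally, let $Tz$ be the minimizer of the Dirichlet integral among the functions in $H^1(B'\cap U)$ which agree with $z$ a.e.\ outside $\omega$. It is unique because $(B'\cap U)\setminus\omega$ has positive measure, and it depends linearly on $z$. The $L^\infty$ bound follows by truncation.
\end{proof}

\begin{remark}\label{r:slice}
Let $\omega$ be a union of balls with $\sum r_k^2\le a$, and let $x\in\R^3$. The sum of the radii of the balls which meet $\partial B_\rho(x)$ has integral in $\rho$ at most $2a$. Hence, in any interval of length $\ell$, the radii $\rho$ such that
\[
\Hf^2(\omega\cap\partial B_\rho(x))\lesssim(a/\ell)^2
\]
form a set of measure at least $3\ell/4$. Note also that, if a $BV$ function vanishes a.e.\ outside $\omega$, then so do its traces on $\partial B_\rho(x)$ for a.e.\ $\rho$.
\end{remark}

The next lemma plays the role of \cite[Proposition 6.3]{DHV}. The exponent $2$ in the first term will be important.

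\begin{lemma}\label{l:harm}
There is a universal $\theta_1\in(0,\theta_0)$ such that, if $(u,\Gamma)$ is stable in $B_1$ and $\Hf^2(J_u)\le\theta\le\theta_1$, then there are $R\in(1/2,1)$ and a bounded harmonic function $h\in H^1(B_R)$ for which $\phi=(u-h)\1_{B_R}$ satisfies
\[
\|\nabla\phi\|^2+\Hf^2(J_\phi\setminus J_u)\lesssim\theta^2+\theta^{5/4}\|\nabla u\|_{B_1}^2.
\]
\end{lemma}

\begin{proof}
Let $D=\|\nabla u\|_{B_1}^2$. Starting from $R_0=1$ and $h_0=0$, we construct radii $R_k$ and bounded harmonic functions $h_k\in H^1(B_{R_k})$ for $k\le5$. We write $\eps_k=\|\nabla(u-h_k)\|^2_{B_{R_k}}$.

Given $h_k$, apply Lemma \ref{l:ext} in $B_{R_k}$ with the crack $J_u$, and set $v=T(u-h_k)$ and $\zeta=u-h_k-v$. Then $\zeta=0$ outside $\omega$, and $\|\nabla v\|^2+\|\nabla\zeta\|^2\lesssim\eps_k$. By Remark \ref{r:slice} we can choose $R_{k+1}\in(\frac9{10}R_k,\frac{19}{20}R_k)$ such that, for $B=B_{R_{k+1}}$, the trace of $\zeta$ on $\partial B$ vanishes outside a set of area $C\theta^2$, and the trace of $v$ is in $H^1(\partial B)$ with Dirichlet integral at most $C\eps_k$.

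Let $h'$ be the harmonic extension of $v|_{\partial B}$. This extension maps $H^1(\partial B)$ into $H^{3/2}(B)\subset W^{1,3}(B)$, see \cite{LM}, so that $\|\nabla h'\|_{L^3(B)}^2\lesssim\eps_k$. By interior estimates, $|\nabla h_k|^2\lesssim D+\eps_k$ in $B$. Since $|\omega|\lesssim\theta^{3/2}$, the function $h_{k+1}=h_k+h'$ satisfies
\[
\|\nabla h_{k+1}\|_{\omega\cap B}\lesssim\theta^{3/4}D^{1/2}+\theta^{1/4}\eps_k^{1/2}.
\]
Let $\phi=(u-h_{k+1})\1_B=(\zeta+v-h')\1_B$. Then $\Hf^2(J_\phi\setminus J_u)\lesssim\theta^2$. As $v-h'\in H^1_0(B)$ and $h_{k+1}$ is harmonic, \eqref{e:S} gives
\[
\eps_{k+1}=\langle\nabla u,\nabla\phi\rangle-\langle\nabla h_{k+1},\nabla\zeta\rangle_B\lesssim\theta\,\eps_{k+1}^{1/2}+\bigl(\theta^{3/4}D^{1/2}+\theta^{1/4}\eps_k^{1/2}\bigr)\eps_k^{1/2}.
\]
By Young's inequality, $\eps_{k+1}\lesssim\theta^2+\theta^{5/4}D+\theta^{1/4}\eps_k$. Since $\eps_0=D$ and $(9/10)^5>1/2$, the lemma holds with $h=h_5$ and $R=R_5$.
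\end{proof}

\section{A determinant inequality}\label{s:det}

In this section we prove the inequality that lets us sum over the time steps. It rests on the telescoping of Gram determinants, as does an estimate of Lai and Wei \cite{LW} for least squares, now often called the elliptical potential lemma.

Let $\e_1,\dots,\e_N$ be the standard basis of $\R^N$, and set $V_i=\Span\{\e_1,\dots,\e_i\}$ and $V_0=\{0\}$. We use the same letter for a quadratic form and for its symmetric bilinear form.

\begin{lemma}\label{l:det}
Let $\bar m\ge1$, and let $A_0\le A_1\le\dots\le A_{\bar m}\le\Lambda A_0$ be positive definite quadratic forms on $\R^N$ with $\rank(A_m-A_0)\le R_m$. Let $E_0,\dots,E_{\bar m}>0$ satisfy
\begin{equation}\label{e:dethyp}
A_0(\e_i,c)^2\le E_m\,A_m(c)\qquad\text{for all $i$, $m$ and all }c\in V_i.
\end{equation}
Then there are $m_i\in\{0,\dots,\bar m\}$ and $c^i\in\e_i+V_{i-1}$ such that
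\[
\sum_{i=1}^N\bigl(A_{m_i}(c^i)+E_{m_i}\bigr)\lesssim\bar m\log\Lambda\sum_{m=1}^{\bar m}R_mE_{m-1}+NE_{\bar m}.
\]
\end{lemma}

\begin{proof}
Let $d_{m,i}$ be the minimum of $A_m$ on $\e_i+V_{i-1}$, and let $\delta_{m,i}=\log(d_{m,i}/d_{0,i})\ge0$. By the Gram--Schmidt procedure $\prod_id_{m,i}=\det A_m$. Hence
\begin{equation}\label{e:tele}
\sum_i\delta_{m,i}=\log\frac{\det A_m}{\det A_0}\le R_m\log\Lambda.
\end{equation}
Fix $i$, write $d_m=d_{m,i}$, and let $y_m$ be the corresponding minimum point. The sequence $d_m$ is nondecreasing. Let $m_i$ be the largest $m$ such that $d_m\le2d_0$, and let $c^i=y_{m_i}$. Since $y_{m-1}$ is $A_{m-1}$-orthogonal to $V_{i-1}$, for $1\le m\le m_i$ we have
\[
A_{m-1}(y_m-y_{m-1})=A_{m-1}(y_m)-d_{m-1}\le d_m-d_0\le2d_0\,\delta_{m,i},
\]
where we used that $x-1\le2\log x$ on $[1,2]$. Therefore, by \eqref{e:dethyp},
\begin{align*}
d_0=A_0(\e_i,y_0)&=\sum_{m=1}^{m_i}A_0(\e_i,y_{m-1}-y_m)+A_0(\e_i,y_{m_i})\\
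&\le\sqrt{2d_0}\,\Bigl(\sum_{m=1}^{m_i}\sqrt{E_{m-1}\delta_{m,i}}+\sqrt{E_{m_i}}\Bigr).
\end{align*}
It follows that
\[
A_{m_i}(c^i)\le2d_0\le8\bar m\sum_{m=1}^{\bar m}E_{m-1}\delta_{m,i}+8E_{m_i}.
\]
Moreover either $m_i=\bar m$ or $\delta_{m_i+1,i}>\log2$. In both cases
\[
E_{m_i}\le E_{\bar m}+2\sum_{m=1}^{\bar m}E_{m-1}\delta_{m,i}.
\]
We conclude by summing over $i$ and using \eqref{e:tele}.
\end{proof}

\section{The main estimate in dimension three}\label{s:3d}

In this section we prove Proposition \ref{p:local} in setting (S). Its assumptions are in force throughout, and $j_0$ is taken as small as needed.

\subsection{Reduction to bounded functions}
The determinants to which we shall apply Lemma \ref{l:det} involve the size of $u_i$. We first subtract from $u_i$ a piecewise constant function, so as to make this size polynomial in $N/j$.

\begin{lemma}\label{l:saw}
There are a set $W$ with $\Hf^2(W)\le j^2/N$, finitely valued functions $q_i,q_i^*\in X(B_{10})$, and functions $\phi_i'\in X_c(B_{10})$ such that:
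\begin{enumerate}[\upshape(i)]
\item $|u_i-q_i|\lesssim N^2/j^2$, $J_{q_i}\subset\Gamma_i\cup W$, and $J_{q_i^*}\subset\Gamma_{i-1}\cup W$;
\item $\phi_i'=q_i-q_i^*$ in $B_1$, $\nabla\phi_i'=0$, and $\sum_i\Hf^2(J_{\phi_i'}\setminus\Gamma_i)\lesssim j^2L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $M>0$, the coarea formula and \eqref{e:morrey} give
\[
\int_0^M\sum_{k\in\mathbb Z}\Hf^2\bigl(B_{10}\cap\partial^*\{u_i\ge\tau+kM\}\setminus J_{u_i}\bigr)\,d\tau=\int_{B_{10}}|\nabla u_i|\lesssim1.
\]
Hence, for $M=CN^2/j^2$ and a suitable $\tau_i$, the function $q_i=\tau_i+M\lfloor(u_i-\tau_i)/M\rfloor$ satisfies $\Hf^2(J_{q_i}\setminus\Gamma_i)\le j^2/N^2$. We set $W=\bigcup_i(J_{q_i}\setminus\Gamma_i)$.

Let $\mathcal P_i$ be the finite partition of $B_{10}$ into the level sets of $(q_1,\dots,q_i)$, with $\mathcal P_0$ trivial. Its interfaces lie in $\Gamma_i\cup W$, so the perimeters in $B_{10}$ of the elements of $\mathcal P_N$ add up to at most $4j$. By slicing, there is $\rho'\in(2,3)$ such that the sections of these elements with $S'=\partial B_{\rho'}$ have total perimeter at most $Cj$ in $S'$.

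For $P\in\mathcal P_{i-1}$, choose among the elements of $\mathcal P_i$ contained in $P$ one, $P^*$, whose section has the largest area. On $P$ we define $q_i^*$ to be the value of $q_i$ on $P^*$. This proves (i).

Let $\phi_i'=(q_i-q_i^*)\1_{B_{\rho'}}$. Then $J_{\phi_i'}\subset\Gamma_i\cup W\cup Y_i$, where $Y_i=S'\cap\bigcup_{P\in\mathcal P_{i-1}}(P\setminus P^*)$. For $x\in S'$ let $\alpha_i(x)$ be the fraction of $S'$ occupied by the element of $\mathcal P_i$ which contains $x$. If $x\in Y_i$ then $\alpha_i(x)\le\alpha_{i-1}(x)/2$. Thus
\[
\sum_i\Hf^2(Y_i)\le\sum_{k\ge1}\Hf^2(\{\alpha_N\le2^{-k}\}).
\]
By the isoperimetric inequality on $S'$, a section with perimeter $p$ which occupies a fraction at most $2^{-k}\le1/2$ has area at most $Cp\min\{p,2^{-k/2}\}$. The last sum is therefore at most $C\sum_kj\min\{j,2^{-k/2}\}\lesssim j^2L$. Since $N\Hf^2(W)\le j^2$, (ii) follows.
\end{proof}

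We now apply Lemma \ref{l:harm} to $u_i$ in $B_{10}$. In view of \eqref{e:morrey}, we obtain functions $h_i$ harmonic in $B_5$ and functions $\phi_i^0\in X_c(B_{10})$ such that
\begin{equation}\label{e:level0}
\phi_i^0=u_i-h_i\ \text{ in }B_5,\qquad\cost_i(\phi_i^0;B_1)\lesssim j^{5/4},\qquad\|\nabla h_i\|_{B_5}\lesssim1.
\end{equation}
On $B_4$ we define $w_i=u_i-q_i-h_i+h_i(0)$. Then
\begin{equation}\label{e:w}
J_{w_i}\subset\Gamma_i\cup W,\qquad\|\nabla w_i\|^2\lesssim j^{5/4},\qquad\|w_i\|_\infty\lesssim N^2/j^2.
\end{equation}

\subsection{Cutting off near a sphere}
Let $\Gamma'=\Gamma_N\cup W$ and $\mu=\Hf^2\llcorner\Gamma'$, so that $\mu$ has mass at most $2j$. We say that $\rho\in(2,3)$ is \emph{good for $i$} if the shells $S_t=\{x:||x|-\rho|<t\}$ satisfy
\begin{equation}\label{e:good}
\mu(S_t)\le Cjt\quad\text{and}\quad\|\nabla u_i\|^2_{S_t}\le Ct\qquad\text{for all }t\in(0,1].
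\end{equation}
If $C$ is a large universal constant, the good radii form a set of measure at least $1/2$, by the weak type estimate for the maximal function on the line.

A function with jumps cannot in general be cut off at a cost bounded by its energy, since the Poincar\'e inequality fails. The next lemma shows that this becomes possible once we control about $j/s$ linear functionals of it and allow a small new crack.

\begin{lemma}\label{l:cut}
Let $\rho$ be good for all $i$ in a nonempty set $I$. Let $U=B_\rho$ and $\mathcal X=\{z\in X(U):J_z\subset\Gamma'\}$. Let $j/(2N)\le s\le j$ and $E=L^2j^{1/4}s$. Then there is a nonnegative quadratic form $b$ on $\mathcal X$ with
\begin{equation}\label{e:b}
\rank b\lesssim L^5j/s,\qquad b(z)\le(N/j)^C\bigl(\|z\|_\infty^2+\|\nabla z\|_U^2\bigr),
\end{equation}
such that the following hold, where $\|z\|_b^2=\|\nabla z\|_U^2+b(z)$.
\begin{enumerate}[\upshape(i)]
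\item For every $z\in\mathcal X$ there is $\phi\in X_c(U)$ with $\phi=z$ in $B_1$, $\|\nabla\phi\|\lesssim\|z\|_b$, and $\Hf^2(J_\phi\setminus J_z)\lesssim E$.
\item If $i\in I$, $z\in\mathcal X$ and $J_z\subset\Gamma_i\cup W$, then $\langle\nabla w_i,\nabla z\rangle_U^2\lesssim E\,\|z\|_b^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: a covering of $S=\partial U$.} There are at most $CL$ dyadic numbers $t\in[s,1/100]$. For each of them fix a maximal $t$-separated subset of $S$, and call a pair $(y,t)$, with $y$ in this subset, \emph{heavy} if $\mu(B_{50t}(y))>st$. By \eqref{e:good} and bounded overlap, there are at most $Cj/s$ heavy pairs for each $t$. For $x\in S$ let
\[
\ell(x)=\min\Bigl\{\frac1{100},\ \min_{(y,t)\text{ heavy}}\Bigl(t+\frac{|x-y|}{100}\Bigr)\Bigr\}.
\]
Then $\ell\ge s$, and $\ell$ is $\frac1{100}$-Lipschitz. Moreover
\begin{equation}\label{e:light}
\mu(B_{10\ell(x)}(x))\le s\,\ell(x)\qquad\text{if }\ell(x)\ge4s.
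\end{equation}
To see this, take a dyadic $t\in(\ell(x)/4,\ell(x)/2]$ and a point $y$ of the corresponding subset with $|x-y|\le t$. By the definition of $\ell$ the pair $(y,t)$ is not heavy, and $B_{10\ell(x)}(x)\subset B_{50t}(y)$.

By Vitali's lemma there are balls $B^k=B_{\ell_k}(x_k)$, $1\le k\le Z$, with $x_k\in S$ and $\ell_k=\ell(x_k)$, which cover $S$ and are such that the balls $\frac15B^k$ are disjoint. If $10B^k$ meets $10B^{k'}$, then $\ell_k$ and $\ell_{k'}$ are comparable. Hence each ball $10B^k$ meets a bounded number of the others. We also have
\begin{equation}\label{e:Z}
Z\lesssim\int_S\ell^{-2}\,d\Hf^2\lesssim1+\sum_{(y,t)\text{ heavy}}\int_S\frac{d\Hf^2(x)}{(t+|x-y|)^2}\lesssim L^2\,\frac js,
\end{equation}
and $Zs^2\le\sum_k\ell_k^2\lesssim1$. We fix $\psi_k\in C_c^\infty(4B^k;[0,1])$ with $|\nabla\psi_k|\lesssim1/\ell_k$ and $\sum_k\psi_k=1$ on $\bigcup_k2B^k$.

Call $k$ \emph{small} if $\ell_k\le C_0s$, and \emph{large} otherwise. The universal constant $C_0\ge4$ is chosen so that, by \eqref{e:light}, Lemmas \ref{l:ext} and \ref{l:harm} apply in $10B^k$ with $\theta=s/\ell_k$ for every large $k$. For large $k$, let $\omega_k$ and $T_k$ be given by Lemma \ref{l:ext} in $10B^k\cap U$ for the crack $\Gamma'$. For small $k$, let $\omega_k=4B^k$ and $T_k=0$. In both cases $\omega_k$ is a union of balls whose squared radii add up to at most $Cs\ell_k$. We set $\omega=\bigcup_k(\omega_k\cap4B^k)$.

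\medskip\noindent
\emph{Step 2: approximation of $\nabla u_i$ by polynomials.} Fix an integer $d\lesssim L$ such that $(4/5)^{2d}\le s^{5/4}$. If $h$ is harmonic in a ball $5B$, the expansion in homogeneous harmonic polynomials gives a polynomial field $P$ of degree at most $d$ with
\begin{equation}\label{e:poly}
\|\nabla h-P\|^2_{4B}\le s^{5/4}\|\nabla h\|^2_{5B}.
\end{equation}
Let $i\in I$. We claim that for each $k$ there is a polynomial field $P_{ik}$ of degree at most $d$ such that $\|P_{ik}\|^2_{4B^k}\lesssim s^2+\|\nabla u_i\|^2_{10B^k}$ and
\begin{equation}\label{e:eta}
\|\nabla u_i-P_{ik}\|^2_{4B^k}+\|\nabla u_i\|^2_{\omega_k\cap4B^k}\lesssim\eta_{ik}:=s^2+\Bigl(\frac s{\ell_k}\Bigr)^{5/4}\|\nabla u_i\|^2_{10B^k}.
\end{equation}
For small $k$ we take $P_{ik}=0$ and use \eqref{e:morrey}. For large $k$, Lemma \ref{l:harm} gives a harmonic function $h$ with $\|\nabla u_i-\nabla h\|^2_{5B^k}\lesssim\eta_{ik}$. The claim then follows from \eqref{e:poly}, from the interior bound for $\nabla h$ on $4B^k$, and from $|\omega_k|\lesssim(s/\ell_k)^{3/2}\ell_k^3$.

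For a dyadic $t$, the sum of $\|\nabla u_i\|^2_{10B^k}$ over the $k$ with $t/2<\ell_k\le t$ is at most $Ct$ by \eqref{e:good}, and at most $CZt^2$ by \eqref{e:morrey}. Hence it is at most $CZ^{1/4}t^{5/4}$. Using \eqref{e:Z} we conclude that
\begin{equation}\label{e:sumeta}
\sum_k\eta_{ik}\lesssim Zs^2+LZ^{1/4}s^{5/4}\lesssim E,\qquad\sum_k\|P_{ik}\|^2_{4B^k}\lesssim1.
\end{equation}

\medskip\noindent
\emph{Step 3: the form $b$ and the proof of \textup{(i)}.} Let $p_k(z)$ be the mean of $T_kz$ on $4B^k\cap U$. Let $\Pi_k$ and $\Pi$ be the orthogonal projections onto the polynomial fields of degree at most $d$, in $L^2(4B^k\cap U)$ and in $L^2(U)$ respectively. We define
\[
b(z)=\sum_k\ell_k\,p_k(z)^2+\frac1E\sum_k\|\Pi_k\nabla(\psi_kT_kz)\|^2+\frac1E\|\Pi\nabla z\|^2.
\]
Since the maps $T_k$ are linear, $b$ is a quadratic form of rank at most $Cd^3Z\lesssim L^5j/s$. By the Poincar\'e inequality on the convex sets $4B^k\cap U$ and by bounded overlap,
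\begin{equation}\label{e:pieces}
\sum_k\|\nabla(\psi_kT_kz)\|_U^2\lesssim\|\nabla z\|_U^2+\sum_k\ell_k\,p_k(z)^2\le\|z\|_b^2.
\end{equation}
As $|p_k(z)|\le\|z\|_\infty$ and $\sum_k\ell_k\lesssim1/s$, the second bound in \eqref{e:b} follows.

Let $\tilde z=\sum_k\psi_kT_kz\in H^1(U)$. Then $\|\nabla\tilde z\|\lesssim\|z\|_b$, and $\tilde z=z$ a.e.\ in $(U\cap\bigcup_k2B^k)\setminus\omega$. Only a bounded number of the sets $\omega_{k'}\cap4B^{k'}$ meet $2B^k$. By Remark \ref{r:slice} we can therefore choose $r_k\in(\ell_k,2\ell_k)$ such that the traces of $z-\tilde z$ on $U\cap\partial B_{r_k}(x_k)$ vanish outside a set of area $Cs^2$. Set
\[
O=\bigcup_kB_{r_k}(x_k),\qquad\phi=(z-\tilde z)\1_{U\setminus O}.
\]
Since $O$ is a neighborhood of $S$, we have $\phi\in X_c(U)$. Since the balls $4B^k$ do not meet $B_1$, we have $\phi=z$ there. Finally $\|\nabla\phi\|\lesssim\|z\|_b$ and $\Hf^2(J_\phi\setminus J_z)\lesssim Zs^2\lesssim E$.

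\medskip\noindent
\emph{Step 4: proof of \textup{(ii)}.} We have $\nabla w_i=\nabla u_i-\nabla h_i$, and in $U$
\[
\nabla z=\nabla\phi+\1_O\nabla(z-\tilde z)+\sum_k\nabla(\psi_kT_kz).
\]
We pair $\nabla u_i$ with each of the three terms. As $J_z\subset\Gamma_i\cup W$ and $\Hf^2(W)\le2js$, we have $\Hf^2(J_\phi\setminus\Gamma_i)\lesssim E$. Hence \eqref{e:S} gives
\[
|\langle\nabla u_i,\nabla\phi\rangle|\lesssim\sqrt E\,\|z\|_b.
\]
The second term vanishes a.e.\ outside $\omega$, and $\|\nabla u_i\|_\omega^2\lesssim E$ by \eqref{e:eta} and \eqref{e:sumeta}. So its contribution obeys the same bound. For the third term we write $\nabla u_i=(\nabla u_i-P_{ik})+P_{ik}$ on $4B^k$. By \eqref{e:eta}, \eqref{e:sumeta}, \eqref{e:pieces} and the definition of $b$,
\[
\Bigl|\sum_k\langle\nabla u_i,\nabla(\psi_kT_kz)\rangle_U\Bigr|\lesssim\Bigl(\sum_k\eta_{ik}\Bigr)^{\frac12}\|z\|_b+\Bigl(\sum_k\|P_{ik}\|^2_{4B^k}\Bigr)^{\frac12}\bigl(E\,b(z)\bigr)^{\frac12}\lesssim\sqrt E\,\|z\|_b.
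\]
It remains to consider $h_i$. Applying \eqref{e:poly} to $h_i$ in $B_5$ and using \eqref{e:level0}, we find
\[
|\langle\nabla h_i,\nabla z\rangle_U|\lesssim s^{5/8}\|\nabla z\|+\|\Pi\nabla z\|\lesssim\sqrt E\,\|z\|_b,
\]
because $s^{5/4}\le j^{1/4}s$. This proves (ii).
\end{proof}

\subsection{Summation over the time steps}

\begin{proof}[Proof of Proposition \ref{p:local} in setting \textup{(S)}]
By Remark \ref{r:groups} the indices split into at most $CL$ groups, each with a common good radius. It is thus enough to find, for one such group $I$ with radius $\rho$, functions $\phi_i$ such that
\begin{equation}\label{e:group}
\sum_{i\in I}\cost_i(\phi_i;B_1)\lesssim j^{5/4}L^{10}.
\end{equation}

Let $U=B_\rho$ and $\bar m=\lceil\log_2N\rceil$. For $1\le m\le\bar m$ let $b_m$ be the form given by Lemma \ref{l:cut} with $s=2^{-m}j$. We identify $\R^I$ with $\R^{\#I}$, keeping the order of the indices. For $c\in\R^I$ and $0\le m\le\bar m$ we set
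\[
z_c=\sum_{i\in I}c_iw_i,\qquad A_m(c)=\|\nabla z_c\|_U^2+\kappa|c|^2+\sum_{l=1}^mb_l(z_c),\qquad\kappa=\frac{j^{5/4}}N.
\]
We claim that the assumptions of Lemma \ref{l:det} hold with
\[
\Lambda=(N/j)^C,\qquad R_m=CL^52^m,\qquad E_m=CL^2j^{5/4}2^{-m}.
\]
The bounds on $\Lambda$ and $R_m$ follow from \eqref{e:w} and \eqref{e:b}. For $m=0$, \eqref{e:dethyp} is the Cauchy--Schwarz inequality, since $A_0(\e_i)\lesssim j^{5/4}$. For $m\ge1$ and $c\in V_i$ we have $J_{z_c}\subset\Gamma_i\cup W$ and
\[
A_0(\e_i,c)=\langle\nabla w_i,\nabla z_c\rangle_U+\kappa c_i.
\]
So \eqref{e:dethyp} follows from Lemma \ref{l:cut}(ii) and from $(\kappa c_i)^2\le\kappa A_0(c)$. Lemma \ref{l:det} now gives $m_i$ and $c^i\in\e_i+V_{i-1}$ with
\begin{equation}\label{e:total}
\sum_{i\in I}\bigl(A_{m_i}(c^i)+E_{m_i}\bigr)\lesssim L^2\cdot L\cdot L^7j^{5/4}+L^2j^{5/4}\lesssim L^{10}j^{5/4}.
\end{equation}

If $m_i=0$ we take $\phi_i=\phi_i^0$, whose cost is at most $CE_0$ by \eqref{e:level0}. If $m_i\ge1$ we take $\phi_i=\phi+\phi_i'$, where $\phi$ is given by Lemma \ref{l:cut}(i) for $z=z_{c^i}$ and $s=2^{-m_i}j$, and $\phi_i'$ by Lemma \ref{l:saw}. Then
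\[
u_i-\phi_i=h_i-h_i(0)+q_i^*-\sum_{k\in I,\ k<i}c^i_k\,w_k\qquad\text{in }B_1,
\]
and the right-hand side jumps only on $\Gamma_{i-1}\cup W$. Hence
\[
\cost_i(\phi_i;B_1)\lesssim A_{m_i}(c^i)+E_{m_i}+\Hf^2(W)+\Hf^2(J_{\phi_i'}\setminus\Gamma_i).
\]
Summing over $i\in I$ and using \eqref{e:total} and Lemma \ref{l:saw}, we obtain \eqref{e:group}.
\end{proof}

\section{The main estimate in planar elasticity}\label{s:2d}

In this section we prove Proposition \ref{p:local} in setting (E). No new crack is needed here, and Bessel's inequality can replace Lemma \ref{l:det}.

We use the approximation theorem of Cagnetti, Chambolle and Scardia \cite{CCS}. It states that, for a disk $B$ and $z\in GSBD^2(B)$, there are a set of finite perimeter $\omega\subset B$ and $v\in H^1(B;\R^2)$ such that
\begin{equation}\label{e:ccs}
v=z\ \text{ in }B\setminus\omega,\qquad\|e(v)\|\lesssim\|e(z)\|,\qquad\Hf^1(\partial^*\omega)+|\omega|^{1/2}\lesssim\Hf^1(J_z).
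\end{equation}
By slicing, the traces of $z$ and $v$ agree on the circles concentric with $B$, except for a set of radii of measure at most $C\Hf^1(J_z)$. We call $h$ a \emph{solution} if $\operatorname{div}\mathbb Ce(h)=0$.

\begin{proof}[Proof of Proposition \ref{p:local} in setting \textup{(E)}]
\emph{Step 1: there are solutions $h_i$ in $B_5$ with $\|e(u_i-h_i)\|^2_{B_5}\lesssim j^{3/2}$.} We argue as in Lemma \ref{l:harm}, starting from $R_0=10$ and $h^0=0$. Suppose that $h^k$ is a solution in $B_{R_k}$ with $\eps_k:=\|e(u_i-h^k)\|^2_{B_{R_k}}\lesssim1$, and let $v,\omega$ be given by \eqref{e:ccs} for $z=u_i-h^k$. By Korn's inequality there is $R_{k+1}\in(\frac9{10}R_k,\frac{19}{20}R_k)$ such that, with $B=B_{R_{k+1}}$, we have $v=z$ on $\partial B$ and $\|v-a\|^2_{H^1(\partial B)}\lesssim\eps_k$ for some rigid motion $a$.

Let $h'$ be the solution in $B$ with boundary values $v$. Since $H^{3/2}(B)\subset W^{1,4}(B)$, elliptic regularity \cite{LM} gives $\|e(h')\|^2_{L^4(B)}\lesssim\eps_k$. Moreover $|e(h^k)|\lesssim1$ in $B$ and $|\omega|\lesssim j^2$. Let $h^{k+1}=h^k+h'$. The function $(u_i-h^{k+1})\1_B$ jumps only on $\Gamma_i$, so its strain is orthogonal to $e(u_i)$ by \eqref{e:S}. Hence
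\[
\eps_{k+1}=-\langle e(h^{k+1}),e(z-v)\rangle_{\omega\cap B}\lesssim\bigl(j+j^{1/2}\eps_k^{1/2}\bigr)\eps_k^{1/2}\lesssim j^{3/2}+j^{1/2}\eps_k,
\]
and we can take $h_i=h^3$.

\medskip\noindent
\emph{Step 2: definition of $\phi_i$.} Apply \eqref{e:ccs} to $u_i-h_i$ in $B_5$. After adding a rigid motion to $h_i$, the resulting function has squared $H^1$ norm at most $Cj^{3/2}$, by Korn's inequality. Hence, for a set of $\rho\in(2,3)$ of measure at least $1/2$, the trace $f_i$ of $u_i-h_i$ on $S=\partial B_\rho$ satisfies
\begin{equation}\label{e:fi}
\|f_i\|^2_{H^1(S)}\lesssim j^{3/2}.
\end{equation}
By Remark \ref{r:groups} it is enough to bound by $Cj^{3/2}L$ the total cost of a group $I$ with a common radius $\rho$.

Let $\Ext$ be the componentwise harmonic extension from $S$ to $B_\rho$, and set
\[
y_i=(u_i-h_i-\Ext f_i)\1_{B_\rho},\qquad\text{so that }J_{y_i}\subset\Gamma_i.
\]
Choose $\phi_i\in y_i+\Span\{y_k:k\in I,\ k<i\}$ with the least value of $\|e(\phi_i)\|$. In $B_1$ the function $u_i-\phi_i$ jumps only on $\Gamma_{i-1}$, and so $\cost_i(\phi_i;B_1)=\|e(\phi_i)\|^2$. We may ignore the indices for which this vanishes. For the others the fields $\xi_i=e(\phi_i)/\|e(\phi_i)\|$ are orthonormal. Since $\langle e(u_i),\xi_i\rangle=0$ by \eqref{e:S},
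\begin{equation}\label{e:two}
\|e(\phi_i)\|=\langle e(y_i),\xi_i\rangle=-\langle e(\Ext f_i),\xi_i\rangle-\langle e(h_i),\xi_i\rangle.
\end{equation}

\medskip\noindent
\emph{Step 3: the first term in \eqref{e:two}.} Let $\{\chi_\beta\}$ be the trigonometric orthonormal basis of $L^2(S;\R^2)$, and let $k_\beta$ be the frequency of $\chi_\beta$. The fields $\nabla\Ext\chi_\beta$ are orthogonal in $L^2$, with squared norms at most $Ck_\beta$. We split $f_i$ at frequency $N$. By \eqref{e:fi} and the Cauchy--Schwarz inequality,
\[
\langle e(\Ext f_i),\xi_i\rangle^2\lesssim j^{3/2}\Bigl(\frac1N+\sum_{1\le k_\beta\le N}k_\beta^{-2}\langle e(\Ext\chi_\beta),\xi_i\rangle^2\Bigr).
\]
By Bessel's inequality, the sum over $i$ is at most $Cj^{3/2}(1+\sum_{k=1}^N1/k)\lesssim j^{3/2}L$.

\medskip\noindent
\emph{Step 4: the second term in \eqref{e:two}.} Let $h$ be a solution in $B_5$, and let $y$ be a linear combination of the $y_i$. Apply \eqref{e:ccs} to $y$ in $B_4$, and choose a radius $r\in(3,4)$ such that $v=y=0$ on $\partial B_r$. Then $\langle e(h),e(v)\rangle_{B_r}=0$, and hence
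\[
|\langle e(h),e(y)\rangle|=|\langle e(h),e(y-v)\rangle_{\omega\cap B_r}|\lesssim j\,\|e(h)\|_{L^\infty(B_4)}\|e(y)\|.
\]
As $y$ is arbitrary, this means that
\[
\sum_i\langle e(h),\xi_i\rangle^2\lesssim j^2\|e(h)\|^2_{L^\infty(B_4)}\lesssim j^2\|h\|^2_{H^3(B_4)}.
\]
Let $\{H_\alpha\}$ be an orthonormal basis of the closed subspace of $L^2(B_5)$ formed by the solutions. By interior estimates and Bessel's inequality, $\sum_\alpha|\nabla^lH_\alpha(x)|^2\lesssim1$ for $x\in B_4$ and $l\le3$. Thus $\sum_\alpha\|H_\alpha\|^2_{H^3(B_4)}\lesssim1$. Up to a rigid motion, $\|h_i\|_{L^2(B_5)}\lesssim1$. Expanding $h_i$ in the basis we obtain
\[
\sum_i\langle e(h_i),\xi_i\rangle^2\lesssim\sum_\alpha\sum_i\langle e(H_\alpha),\xi_i\rangle^2\lesssim j^2.
\]
Together with \eqref{e:two} and Step 3, this completes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:pack}}\label{s:proof}

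In this section we iterate Proposition \ref{p:local}. We fix $t$ and write $\mu=\Hf^{n-1}\llcorner\Gamma(t)$.

\begin{proof}[Proof of Theorem \ref{thm:pack}]
Let $C_*$ be the constant of Lemma \ref{l:time}. We call a finite family of disjoint balls $B_{r_k}(x_k)\subset\Omega\setminus K(0)$ a \emph{$j$-family} if
\[
\mu(B_{r_k}(x_k))\le j\,r_k^{n-1}\ \text{ for all }k,\qquad\Sigma:=\sum_kr_k^{n-1}\ge C_*\exp(-j^{-1/100}).
\]

\emph{Step 1.} We claim that, if $j\le j_1$ and $j_1$ is a small universal constant, then for every $j$-family some of the balls $B_{r_k/10}(x_k)$ form a $j^{9/8}$-family.

Let $N\ge2$ be the least integer with $C_*N^{-1/2}\le j^2\Sigma$. Then $N\le2+j^{-4}\exp(2j^{-1/100})$, so that $\log(N/j)\lesssim j^{-1/100}$. Take the times given by Lemma \ref{l:time}. We rescale each ball $B_{r_k}(x_k)$ to $B_{10}$ and apply Proposition \ref{p:local}, with $100j$ in place of $j$. Scaling back and adding the resulting functions, which have disjoint supports, we obtain $\phi_i\in X_c(\Omega)$. Lemma \ref{l:time}, with $O=\bigcup_kB_{r_k/10}(x_k)$, then gives
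\[
\sum_k\mu(B_{r_k/10}(x_k))\lesssim j^{5/4}\log^{11}(N/j)\,\Sigma+j^2\Sigma\lesssim j^{57/50}\,\Sigma.
\]
Note that $57/50>9/8$. By Chebyshev's inequality, if $j_1$ is small, the indices with
\[
\mu(B_{r_k/10}(x_k))\le j^{9/8}(r_k/10)^{n-1}
\]
account for at least half of $\Sigma$. For these indices, again if $j_1$ is small,
\[
\sum(r_k/10)^{n-1}\ge\frac{C_*}{200}\exp(-j^{-1/100})\ge C_*\exp\bigl(-(j^{9/8})^{-1/100}\bigr).
\]
This proves the claim.

\medskip\noindent
\emph{Step 2.} Suppose that the conclusion of the theorem fails for some family of balls. Then it fails for a finite subfamily. Since $\Gamma(t)$ is rectifiable, the points at which $\mu$ has positive lower $(n-1)$-dimensional density are dense in $K(t)$. All the inequalities involved are strict. We may therefore shrink the balls and move their centers slightly, and obtain a $j$-family whose centers are such points.

Now apply Step 1 infinitely many times. The families obtained are nonempty, and their centers form a decreasing sequence of finite sets. Hence one center $x_k$ belongs to all of them, and
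\[
\mu(B_{10^{-l}r_k}(x_k))\le j^{(9/8)^l}\,(10^{-l}r_k)^{n-1}\qquad\text{for all }l\ge0.
\]
This contradicts the positivity of the lower density at $x_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let
\[
F=\Bigl\{x\in K(t)\setminus K(0):\lim_{r\to0}r^{1-n}\mu(B_r(x))=0\Bigr\}.
\]
Given $j\le j_1$, every $x\in F$ is the center of a ball $B_r(x)\subset\Omega\setminus K(0)$ with $r<j$ and $\mu(B_r(x))<jr^{n-1}$. By Vitali's lemma we can select disjoint balls $B_{r_k}(x_k)$ among these so that the balls $B_{5r_k}(x_k)$ cover $F$. Theorem \ref{thm:pack} gives $\sum_kr_k^{n-1}\le C_*\exp(-j^{-1/100})$. Letting $j\to0$ we obtain $\Hf^{n-1}(F)=0$.

Since $\Hf^{n-1}(\Gamma(t))<\infty$, the measure $\mu$ has density zero at $\Hf^{n-1}$-a.e.\ point outside $\Gamma(t)$, see \cite[Section 2.9]{AFP}. Hence, up to null sets,
\[
K(t)\setminus\Gamma(t)\subset F\cup\bigl(K(0)\setminus\Gamma(0)\bigr),
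\]
and the right-hand side is $\Hf^{n-1}$-negligible.

Finally, $u(t)$ has no jumps in the open set $\Omega\setminus K(t)$. It is therefore locally $H^1$ there; in setting (E) this follows from \eqref{e:ccs}. By \eqref{e:S} it is a weak solution of the Laplace equation, or of the system $\operatorname{div}\mathbb Ce(u)=0$, and so it is smooth.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{BG} J.-F. Babadjian, A. Giacomini, Existence of strong solutions for quasi-static evolution in brittle fracture, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 13 (2014).

\bibitem{CCS} F. Cagnetti, A. Chambolle, L. Scardia, Korn and Poincar\'e--Korn inequalities for functions with a small jump set, \emph{Math. Ann.} 383 (2022).

\bibitem{Ch} A. Chambolle, A density result in two-dimensional linearized elasticity, and applications, \emph{Arch. Ration. Mech. Anal.} 167 (2003).

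\bibitem{CCI} A. Chambolle, S. Conti, F. Iurlano, Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy, \emph{J. Math. Pures Appl.} 128 (2019).

\bibitem{CFI} S. Conti, M. Focardi, F. Iurlano, Existence of strong minimizers for the Griffith static fracture model in dimension two, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 36 (2019).

\bibitem{DM} G. Dal Maso, Generalised functions of bounded deformation, \emph{J. Eur. Math. Soc.} 15 (2013).

\bibitem{DFT} G. Dal Maso, G. A. Francfort, R. Toader, Quasistatic crack growth in nonlinear elasticity, \emph{Arch. Ration. Mech. Anal.} 176 (2005).

\bibitem{DT} G. Dal Maso, R. Toader, A model for the quasi-static growth of brittle fractures: existence and approximation results, \emph{Arch. Ration. Mech. Anal.} 162 (2002).

\bibitem{De} F. Deangelis, Solution of the Mumford--Shah conjecture, arXiv:2609.26732.

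\bibitem{DCL} E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set, \emph{Arch. Ration. Mech. Anal.} 108 (1989).

\bibitem{DHV} G. De Philippis, J. Hirsch, G. Vescovo, Regularity of minimizers for a model of charged droplets, arXiv preprint, January 2019.

\bibitem{FL} G. A. Francfort, C. J. Larsen, Existence and convergence for quasi-static evolution in brittle fracture, \emph{Comm. Pure Appl. Math.} 56 (2003).

\bibitem{FM} G. A. Francfort, J.-J. Marigo, Revisiting brittle fracture as an energy minimization problem, \emph{J. Mech. Phys. Solids} 46 (1998).

\bibitem{FLS} M. Friedrich, C. Labourie, K. Stinson, Strong existence for free discontinuity problems in linear elasticity, arXiv:2402.09396.

\bibitem{FS} M. Friedrich, F. Solombrino, Quasistatic crack growth in 2d-linearized elasticity, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018).

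\bibitem{LLN} C. Labourie, A. Lemenant, M. Nahon, Regularity of planar Griffith minimizers with connected cracks through a monotonicity formula, arXiv:2611.09562.

\bibitem{LW} T. L. Lai, C. Z. Wei, Least squares estimates in stochastic regression models with applications to identification and control of dynamic systems, \emph{Ann. Statist.} 10 (1982).

\bibitem{LM} J.-L. Lions, E. Magenes, \emph{Non-homogeneous boundary value problems and applications}, Vol. I, Springer, 1972.

\bibitem{MR} A. Mielke, F. Rindler, Reverse approximation of energetic solutions to rate-independent processes, \emph{NoDEA Nonlinear Differential Equations Appl.} 16 (2009).

\end{thebibliography}

\end{document}
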